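\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, fullpage, enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathbf d}
\newcommand{\mm}{\mathbf m}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}

\begin{document}
\title{Counting moduli spaces of representations of special biserial algebras}
\author{Claude}
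\date{Autonomous unpublished manuscript}
\subjclass[2020]{16G20, 14D20, 32G15}
\keywords{Masur--Veech volumes, moduli spaces, Schur representations, special biserial algebras, train tracks}

\begin{abstract}
We prove that the number of one-parameter families of Schur representations of dimension at most $D$ of a special biserial algebra is either bounded or asymptotic to $cD^r$, where $r\geq 2$ is an integer and $c$ is expressed through Masur--Veech volumes. The same law counts the stable decompositions whose moduli space is any prescribed product of projective spaces. The proof identifies these decompositions with integral weights on finitely many train tracks, which are then counted in strata of flat surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We work over an algebraically closed field $K$ of characteristic zero. By an algebra we mean a finite-dimensional bound quiver algebra over $K$.

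King's construction \cite{K} attaches projective moduli spaces to an algebra. Their geometry is governed by the families of stable representations, all of which are Schur. One would like to read off the complexity of an algebra from these spaces, see \cite{CKW, CC}. Two questions arise: what do the moduli spaces look like, and how many of them are there?

For special biserial algebras, the first question was answered by Carroll, Chindris, Kinser and Weyman \cite{CCKW}. Every irreducible component of a moduli space has the form $\PP^{m_1}\times\cdots\times\PP^{m_l}$, where the $m_i$ are the multiplicities of $l$ pairwise orthogonal one-parameter families of Schur representations. (See \cite{Gil} for recent work on other tame algebras.) On the second question, Schroll, Treffinger and Valdivieso \cite{STV} showed that such a family exists as soon as there are infinitely many Schur representations. The families of all indecomposable representations can be exponentially numerous, but this says little about the Schur ones.

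Here we answer the second question. Call a collection of pairwise orthogonal one-parameter families of Schur representations, with multiplicities $\mm=(m_1,\ldots,m_l)$, a \emph{Schur system of shape $\mm$} (Definition \ref{def-system}). Let $N_\mm(A,D)$ be the number of these of total dimension at most $D$. In particular, $N_{(1)}(A,D)$ counts the one-parameter families themselves.

\begin{theorem}\label{main-thm}
Let $A$ be a special biserial algebra and $\mm$ a partition. Either $N_\mm(A,D)$ is constant for large $D$, or there are an integer $r\geq 2$ and a constant $c>0$ such that
$$N_\mm(A,D)\sim c\,D^r \qquad (D\to\infty).$$
The constant $c$ is a finite sum of positive rational multiples of products of reciprocals of Masur--Veech volumes.
\end{theorem}

Thus linear growth, fractional exponents and logarithmic factors never occur. Every integer $r\geq2$ does occur (Example \ref{ex-chain}). The theorem falls short of the larger aims of this line of research, since our method depends on the combinatorics of bands. It says nothing about arbitrary tame algebras, and it does not settle the second brick-Brauer--Thrall conjecture, for whose present state see \cite{MP}.

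In Proposition \ref{prop-model} we identify Schur systems with integral weights on finitely many train tracks. For gentle algebras, closely related descriptions are known in terms of laminations \cite{GLS} and discrete interval exchanges \cite{DLP}, and flat surfaces appear in \cite{HKK}. Mirzakhani's count of simple closed curves \cite{Mir} does not apply directly, because our tracks need not be maximal and may carry a set of laminations of Thurston measure zero. We therefore prove a counting theorem for arbitrary train tracks (Theorem \ref{track-thm}). Its main step is a finite decomposition of the cone of weights into products of rays and of cones modeled on strata of flat surfaces. The flat structures come from an argument of Calabi \cite{Cal}, and the count in each stratum adapts the method of Delecroix, Goujard, Zograf and Zorich \cite{DGZZ1, DGZZ2}.

\section{Representation varieties and Schur systems}
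\subsection{Representation varieties}
For an algebra $A$ and a dimension vector $\dd$, let $\rep(A,\dd)$ be the variety of $\dd$-dimensional representations, with its action of $\GL(\dd)$. We write $|\dd|$ for the total dimension. A representation is \emph{Schur} if its endomorphism algebra is $K$. A \emph{Schur family} is an irreducible component of some $\rep(A,\dd)$ that contains a Schur representation and is not an orbit closure. For irreducible components $C$ and $C'$, let $\hom(C,C')$ be the generic value of $\dim\Hom_A(X,X')$ on $C\times C'$.

\begin{definition}\label{def-system}
A \emph{Schur system} is a formal sum $m_1C_1+\cdots+m_lC_l$, where $l$ and the $m_i$ are positive integers and the $C_i\subseteq\rep(A,\dd_i)$ are distinct Schur families with $\hom(C_i,C_j)=0$ for $i\neq j$. Its \emph{shape} is the partition with parts $m_i$, and its \emph{dimension} is $\sum_i m_i|\dd_i|$.
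\end{definition}

\subsection{Moduli spaces of representations}
This subsection explains what Theorem \ref{main-thm} says about moduli spaces, and is not used in its proof. Recall that a non-zero representation $X$ is $\theta$-stable if $\theta(X)=0$ and $\theta(U)<0$ for all proper non-zero subrepresentations $U$. We write $\M(C)^{ss}_\theta$ for King's moduli space of a closed invariant subvariety $C$.

Let $A$ be special biserial. Take the $\theta$-stable decomposition \cite{CK} associated with a positive-dimensional irreducible component of a moduli space, and omit the orbit closures. By \cite[\S4.3]{CCKW}, what remains is a Schur system $\sum m_iC_i$, and the component is isomorphic to
\begin{equation}\label{eq-moduli}
\M\big(\overline{C_1^{\oplus m_1}\oplus\cdots\oplus C_l^{\oplus m_l}}\big)^{ss}_\theta\simeq\PP^{m_1}\times\cdots\times\PP^{m_l}.
\end{equation}
The proof given there yields \eqref{eq-moduli} whenever every $C_i$ contains a $\theta$-stable point.

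Conversely, every Schur system satisfies \eqref{eq-moduli} for some $\theta$, by an argument going back to Domokos (see \cite[Lemma 2.5]{CKW}). Choose general $X_i\in C_i$ and put $X=\bigoplus X_i$. Since $A$ is tame, $\tau X\simeq X$ by \cite{CB}. The weight of a minimal projective presentation of $X$ is therefore
$$\theta(U)=\dim\Hom_A(X,U)-\dim\Hom_A(U,X).$$
It vanishes on $X_i$. If $0\neq U\subsetneq X_i$, then $\Hom_A(X,U)=0$ and $\Hom_A(U,X)\neq0$. Hence every $X_i$ is $\theta$-stable.

\section{Train tracks}\label{track-sec}
\subsection{Definition}
A \emph{train track} $\T$ consists of finitely many \emph{switches}, each having two \emph{sides}. Each side is a non-empty, finite, linearly ordered set of \emph{ends}. The set of all ends is partitioned into pairs, called \emph{branches}. No ambient surface or recurrence condition is imposed.

A \emph{weight} assigns a real number $w_p$ to each branch $p$, and hence to its two ends, so that at each switch $x$ the sums over the two sides have a common value $w_x$. The weights form a vector space $V(\T)$. It contains the lattice $V_\ZZ(\T)$ of integral weights and the open cone $V_+(\T)$ of strictly positive weights. The \emph{complexity} of $\T$ is
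$$\kappa(\T)=\#\{\text{branches}\}-\#\{\text{switches}\}=\frac12\sum_{\text{sides }\sigma}(|\sigma|-1)\geq 0.$$
A connected track of complexity zero is called a \emph{circle}.

Let $w\in V_+(\T)$. For each side $\sigma$ of a switch $x$, cut the interval $I_\sigma=[0,w_x]$ into consecutive blocks $I_e$, $e\in\sigma$, whose lengths are the weights. The interior cut points are called \emph{cusps}. We have two kinds of order-reversing isometries: between the two intervals $I_\sigma$ of a switch, and between the two blocks $I_e$ of a branch.

Identify the two intervals of each switch by their isometry. For each branch, attach a rectangle along its two blocks, so that its vertical segments join corresponding points. Finally, delete the closed vertical sides of all rectangles. The result is an oriented open surface $X(w)$ with a vertical foliation and a transverse measure.

A leaf can terminate only at a cusp. The \emph{length} of a leaf is the number of rectangles it crosses, counted with multiplicity. A \emph{connection} is a leaf that terminates in both directions. When two cusps on opposite sides of a switch are identified, we speak of a connection of length $0$.

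The \emph{itinerary} of a point of $I_\sigma$ is the sequence of ends through which its leaf departs from successive switches, starting on the side $\sigma$. The points with a given periodic itinerary form an open interval $J$. Following the leaves for one minimal period is a translation of $J$ into itself, and so is the identity. These leaves are therefore closed, and they sweep out a \emph{cylinder} of \emph{width} $|J|$.

If $w$ is integral, every point of $I_\sigma\setminus\ZZ$ lies on a closed leaf, and all widths are integers. The \emph{shape} of $w$ is the partition formed by the widths of its cylinders. This section is devoted to the following result.

\begin{theorem}\label{track-thm}
Let $\T$ be a train track, $\mm$ a partition, and $\ell(w)=\sum_p\ell_pw_p$ with positive integers $\ell_p$. The number of integral $w\in V_+(\T)$ of shape $\mm$ with $\ell(w)\leq D$ is either constant for large $D$, or asymptotic to $cD^r$ with $r$ and $c$ as in Theorem \ref{main-thm}.
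\end{theorem}

\subsection{Decomposing the cone of weights}
We begin with a version of the usual splitting of train tracks.

\begin{lemma}\label{lem-split}
The cone $V_+(\T)$ is a finite disjoint union of cells, each of which is the image of a cone $V_+(\T')$ under an injective linear map that is bijective on integral points and preserves shapes. Each cell is of one of two kinds.
\begin{enumerate}[(a)]
\item Its weights have a connection of length $0$, and $\kappa(\T')<\kappa(\T)$.
\item It is open in $V(\T)$, we have $\kappa(\T')=\kappa(\T)$, and every connection has some length $j\geq1$ and becomes a connection of length $j-1$ for $\T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $w$, call a pair of ends on opposite sides of a switch a \emph{turn} if their blocks overlap in an interval of positive length. We partition $V_+(\T)$ according to the set of turns.

Fix such a set. The switches of $\T'$ are the branches $p=\{e,e'\}$ of $\T$. The two sides of $p$ are the lists of turns involving $e$ and $e'$, in the order in which they occur along $I_e$ and $I_{e'}$. The branches of $\T'$ are the turns. The lengths of the overlaps form a positive weight on $\T'$, integral if $w$ is. Conversely, a positive weight on $\T'$ determines $w$ by summation, and its entries are the overlap lengths for $w$. This gives the required bijection. The two tracks have the same leaves, with the roles of the two kinds of isometries exchanged, and their itineraries determine one another. Hence shapes are preserved.

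A switch with $a$ and $a'$ ends on its two sides and $k$ connections of length $0$ has $a+a'-1-k$ turns. Summing over the switches shows that $\kappa(\T)-\kappa(\T')$ is the number of connections of length $0$. If there are none, the set of turns is unchanged by a small perturbation of $w$. In that case a connection that crosses $j$ rectangles passes through $j-1$ turns.
\end{proof}

\begin{definition}
A cone is \emph{basic} if it is either the ray of positive weights on a circle, or a non-empty open rational polyhedral cone $U\subseteq V_+(\T)$ of the following kind: $\T$ is connected, is not a circle, has $b$ branches, and no weight in $U$ has a connection of length at most $2b$.
\end{definition}

On a circle, the weight with all entries equal to $m$ has shape $(m)$.

\begin{prop}\label{prop-decomp}
The cone $V_+(\T)$ is a finite disjoint union of images of products $U_1\times\cdots\times U_s$ of basic cones under injective linear maps. These maps are bijective on integral points, and the shape of the image of $(w_1,\ldots,w_s)$ is the union of the shapes of the $w_j$.
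\end{prop}

\begin{proof}
We use induction on $\kappa(\T)$. The cone of a track is the product of the cones of its connected components, so we may assume that $\T$ is connected. We may also assume that it is not a circle. Let $b$ be its number of branches.

Apply Lemma \ref{lem-split} up to $2b+1$ times in succession, stopping on a cell as soon as case (a) occurs. The induction hypothesis applies to the cells on which we stop. The other cells are open in $V(\T)$. Their weights have no connection of length $j\leq2b$, since such a connection forces case (a) by step $j+1$. These cells are therefore basic.
\end{proof}

\subsection{Flat structures}
Let $\widehat X\to X(w)$ be the double cover that orients the foliation. It may be disconnected. Denote its involution by $\iota$. The transverse measure lifts to a closed, nowhere vanishing $1$-form $\alpha$ with $\iota^*\alpha=-\alpha$. Call a path \emph{positive} if $\alpha$ is positive on its tangent vectors. For connected $\T$, we say that $w$ is \emph{transitive} if it has no connection of length $0$ and every point of $\widehat X$ lies on a closed positive curve.

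\begin{lemma}\label{lem-transitive}
Every weight in a basic cone that does not come from a circle is transitive.
\end{lemma}

\begin{proof}
We first show that no closed leaf has length at most $2b$. Otherwise, consider the two boundary curves of its cylinder. Each meets the deleted vertical sides, by maximality of the cylinder. Its part in $X(w)$ thus consists of connections of length at most $2b$, and is therefore empty. So the cylinder fills every rectangle that it meets. As there is no connection of length $0$, every switch on the cylinder has one end on each side. Then $\T$ is a circle, a contradiction.

Now fix $z\in\widehat X$, and let $W$ be the set of endpoints of positive paths starting at $z$. It is open and non-empty. It is a union of leaves, because a positive path followed by a segment of a leaf can be perturbed to a positive path with the same endpoints. Moreover, $W$ meets the horizontal middle segment of each of the $2b$ rectangles of $\widehat X$ in an upper interval. Hence the frontier of $W$ is a union of leaves that meets each such segment at most once.

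A leaf in this frontier would project to a closed leaf or a connection of length at most $2b$. So the frontier is empty, and $W$ is the connected component of $z$. In particular $z\in W$. Smoothing the corner gives a closed positive curve through $z$.
\end{proof}

By a \emph{flat surface} we mean a closed connected half-translation surface $S$, with a non-empty finite set $\Sigma$ of marked points that contains all its cone points. Cone angles are positive multiples of $\pi$. A \emph{stratum} is the moduli space of flat surfaces with given angles at the marked points, and with trivial or non-trivial linear holonomy. If $(\widehat S,\widehat\Sigma)$ is the orientation double cover, periods give local orbifold coordinates on the stratum, with values in the anti-invariant cohomology $H^1(\widehat S,\widehat\Sigma;\CC)^-$. Every stratum has complex dimension at least $2$.

A flat surface is \emph{square-tiled} if it is glued from unit squares with horizontal and vertical sides, with $\Sigma$ among the vertices. Equivalently, its periods lie in $\ZZ+i\ZZ$. Removing $\Sigma$ and the vertical saddle connections then leaves finitely many cylinders, whose widths form the \emph{shape} of the surface.

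The next proof follows Calabi \cite{Cal}.

\begin{lemma}\label{lem-chart}
Let $w$ be transitive and $V=V(\T)$. There are $y\in V$, a neighborhood $\Omega$ of $w+iy$ in $V\otimes\CC$, and a period chart $q\colon\Omega\to\Q$ of a connected component $\Q$ of a stratum, such that:
\begin{enumerate}[(a)]
\item the lattice of integral periods is $V_\ZZ+iV_\ZZ$;
\item away from the marked points, the vertical measured foliation of $q(w'+iy')$ is isomorphic to that of $X(w')$.
\end{enumerate}
\end{lemma}

\begin{proof}
As there is no connection of length $0$, the surface $\widehat X$ is the interior of a compact surface with boundary. Each boundary component contains a cusp. Indeed, it would otherwise have a collar of closed leaves, and no closed positive curve can meet such a collar.

The cusps cut the boundary into arcs. Near each arc choose a function $h$ that has positive derivative along the oriented leaves, tends to $0$ at the arc, and equals the signed vertical distance from the cusp near each of the two leaves issuing from its cusps. These functions can be chosen anti-invariantly, and they glue along those leaves. The pair $(\alpha,dh)$ identifies a region along each arc with a flat half-disc without its center. Cutting off $h$, we obtain an exact form $\beta_0$ on $\widehat X$ with $\alpha\wedge\beta_0>0$ outside a compact set.

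A closed positive curve extends to an immersed annulus $S^1\times(-1,1)$ all of whose circles are positive. Push forward a bump form $\pm f(s)\,ds$, with $s\in(-1,1)$ and the appropriate sign. This gives a compactly supported closed form $\beta_j$ with $\alpha\wedge\beta_j\geq0$, and with strict inequality near the curve. By transitivity and compactness, there are finitely many such forms for which
$$\beta=\beta_0+R\sum_j\beta_j$$
satisfies $\alpha\wedge\beta>0$ everywhere when $R$ is large. Replacing $\beta$ by $(\beta-\iota^*\beta)/2$, we may assume that it is anti-invariant. Then $\alpha+i\beta$ defines a translation structure on $\widehat X$, whose completion $\widehat S$ adds one cone point for each boundary component. The quotient by $\iota$ is a flat surface.

We have $H^1(\widehat S,\widehat\Sigma)=H^1_c(\widehat X)\simeq H_1(\widehat X)$, also with integer coefficients, and $\widehat X$ retracts onto the oriented double cover of the track. Thus integration across the rectangles identifies $H^1(\widehat S,\widehat\Sigma;\RR)^-$ with $V$, and its integral classes with $V_\ZZ$. The class of $\alpha$ is $w$. Let $y$ be the class of $\beta$.

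Choose, linearly in $v\in V$, a compactly supported anti-invariant closed form $\eta(v)$ of class $v$. For $w'+iy'$ near $w+iy$, the forms
$$\alpha'=\alpha+\eta(w'-w),\qquad \beta'=\beta+\eta(y'-y)$$
define a flat surface $q(w'+iy')$ in the same stratum, with periods $w'+iy'$. This proves (a). The form $\alpha'$ is still positive on horizontal segments, and it equals $\alpha$ near the boundary. Its primitive is therefore a new horizontal coordinate on each rectangle, which gives the rectangle of $p$ the width $w'_p$. These coordinates yield (b).
\end{proof}

\subsection{Counting integral weights}
Let $\Q$ be a connected component of a stratum, of complex dimension $r$. The \emph{Masur--Veech measure} $\nu$ is Lebesgue measure in period coordinates, normalized by the lattice of integral periods. Let $\Q_{\leq a}$ be the locus of area at most $a$. The \emph{Masur--Veech volume} is $v(\Q)=\nu(\Q_{\leq1})$, so that $\nu(\Q_{\leq a})=v(\Q)a^r$. Surfaces are always counted with weight the reciprocal of the order of their automorphism group. We use two known facts.
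\begin{enumerate}
\item[(F1)] The volume $v(\Q)$ is finite, and $\SL_2(\RR)$ acts ergodically on the locus of area one, preserving the induced measure \cite{Mas, Vee1, Vee2}. By Moore's theorem \cite{Moo}, every non-trivial unipotent element also acts ergodically.
\item[(F2)] The number of square-tiled surfaces in $\Q_{\leq a}$ is asymptotic to $v(\Q)a^r$ as $a\to\infty$; see \cite{Zor, EO1} for trivial holonomy and \cite{EO2, DGZZ2} for non-trivial holonomy.
\end{enumerate}

The following is the equidistribution argument of \cite{DGZZ1, DGZZ2}, with the widths of the cylinders prescribed.

\begin{lemma}\label{lem-equi}
Let $\mu_T$ be $T^{-2r}$ times the counting measure on the surfaces $T^{-1}S$, where $S\in\Q$ is square-tiled of shape $\mm$. As $T\to\infty$, the measures $\mu_T$ converge, on compactly supported continuous functions, to $\delta(\Q,\mm)\,\nu$. Here $\delta(\Q,\mm)=\rho/v(\Q)$ for a rational number $\rho\geq0$, which is positive if some such $S$ exists.
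\end{lemma}

\begin{proof}
There are finitely many combinatorial ways to glue vertical cylinders of widths $\mm$ along saddle connections so as to obtain a surface in $\Q$. Fix one. The remaining parameters are the lengths of the saddle connections and the twists. The lengths are positive, the two boundaries of each cylinder have equal length, and each twist lies between $0$ and that length. These parameters are coordinates for the imaginary parts of the periods, so they range over a rational polyhedral cone of dimension $r$. Square-tiled surfaces correspond to its integral points. The area is an integral linear function with bounded sublevel sets on the cone. Counting lattice points and dividing by the symmetries of each gluing gives
\begin{equation}\label{eq-mass}
\mu_T(\Q_{\leq a})\longrightarrow\rho\,a^r,
\end{equation}
with $\rho$ as in the statement.

Define $\nu_T$ in the same way as $\mu_T$, using all square-tiled surfaces. Then $\nu_T\to\nu$ in each chart, and $\nu_T(\Q_{\leq a})\to\nu(\Q_{\leq a})$ by (F2). So no mass of $\nu_T$ escapes to infinity within $\Q_{\leq a}$. Since $\mu_T\leq\nu_T$, every subsequential limit of $\mu_T$ has the form $f\nu$ with $0\leq f\leq1$, and by \eqref{eq-mass} it gives mass $\rho a^r$ to $\Q_{\leq a}$.

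The shear $(x,y)\mapsto(x,x+y)$ permutes the square-tiled surfaces of shape $\mm$, so it preserves $f$. By (F1), $f$ is almost everywhere a function of the area. The masses of the sets $\Q_{\leq a}$ now force $f=\rho/v(\Q)$. Thus all subsequential limits agree.
\end{proof}

Let $U$ be an open subset of $V_+(\T)$ and $r=\dim V(\T)$. We say that $\mm$ has \emph{density $\delta$ on $U$} if, for every bounded convex $B\subseteq U$,
$$\#\{w\in TB\cap V_\ZZ(\T)\mid w\text{ has shape }\mm\}=\big(\delta\vol(B)+o(1)\big)T^r.$$
Here $\vol$ is normalized by $V_\ZZ(\T)$. By approximation, it suffices to check this on small boxes.

\begin{prop}\label{prop-density}
Let $w$ be transitive and let $\Q$ be as in Lemma \ref{lem-chart}. Then $\dim V(\T)\geq2$, and $\mm$ has density $\delta(\Q,\mm)$ on a neighborhood of $w$. This density is positive if $w$ is integral of shape $\mm$.
\end{prop}

\begin{proof}
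We have $r=\dim V(\T)=\dim_\CC\Q\geq2$. Take closed boxes $B,B'$ with $B+iB'\subseteq\Omega$. By Lemma \ref{lem-chart}, the surface $T\,q(w'+iy')$ is square-tiled of shape $\mm$ exactly when $Ty'$ is integral and $Tw'$ is integral of shape $\mm$. By Lemma \ref{lem-equi}, the number of such pairs $(w',y')\in B\times B'$ is
$$\big(\delta(\Q,\mm)\vol(B)\vol(B')+o(1)\big)T^{2r}.$$
Dividing by the number of lattice points in $TB'$ gives the density.

If $w$ is integral of shape $\mm$, choose a rational $y'$ near $y$ and stretch $q(w+iy')$ vertically by a suitable integer. This gives a square-tiled surface of shape $\mm$ in $\Q$, so $\delta(\Q,\mm)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{track-thm}]
Let $U$ be a basic cone that does not come from a circle. By Lemma \ref{lem-transitive} and Proposition \ref{prop-density}, it has dimension at least $2$, and every partition has a locally constant density on it. This density is constant because $U$ is connected. It vanishes only if $U$ has no integral point of that shape.

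By Proposition \ref{prop-decomp}, our counting function is a finite sum of terms, each of which counts the integral $(w_1,\ldots,w_s)\in U_1\times\cdots\times U_s$ with $\ell\leq D$ and with prescribed shapes $\mm_1,\ldots,\mm_s$ whose union is $\mm$. The pullback of $\ell$ is rational, and is positive on the non-zero points of the closure of the product.

Consider a term that is not identically zero. On a factor coming from a circle, the shape determines $w_j$. If all factors are of this kind, the term is eventually constant. Otherwise, let $U'$ be the product of the remaining factors, let $r'\geq2$ be its dimension, and let $\delta_j>0$ be the densities on these factors. The circles change the bound $D$ only by a constant. Approximating the polytope $P=\{u\in U'\mid\ell(u)\leq1\}$ by products of boxes, we find that the term is asymptotic to
$$\Big(\prod_j\delta_j\Big)\vol(P)\,D^{r'}.$$
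The number $\vol(P)$ is positive and rational, and each $\delta_j$ is a rational multiple of the reciprocal of a Masur--Veech volume. Adding the terms proves the theorem.
\end{proof}

\section{Schur systems of special biserial algebras and proof of the main result}
\subsection{Special biserial algebras and bands}
An algebra $A=KQ/I$ is \emph{special biserial} if at most two arrows start and at most two arrows end at each vertex, and each arrow can be prolonged by at most one arrow on either side to a path outside $I$. It is a \emph{string algebra} if, in addition, $I$ is generated by paths.

Factoring out the socles of the non-uniserial indecomposable projective-injective representations turns a special biserial algebra into a string algebra, and loses only finitely many indecomposable representations \cite{WW}. This does not change the Schur systems. We therefore assume from now on that $A$ is a string algebra.

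A \emph{string} is a reduced walk in $Q$ all of whose directed subwalks lie outside $I$. A \emph{band} is a closed walk which is not a proper power and all of whose powers are strings. We consider bands up to rotation and inversion, and regard them as periodic bi-infinite walks. The indecomposable representations are the string modules and the band modules $M(b,\lambda,k)$, with $\lambda\in K^*$ and $k\geq1$ \cite{WW, BR}. Those with $k\geq2$ are not Schur.

A \emph{kiss} from a band $b$ to a band $b'$ is a finite, possibly trivial, string $u$ that occurs in $b$ with both adjacent arrows pointing away from $u$, and in $b'$ with both adjacent arrows pointing towards $u$. Krause's description of morphisms \cite{Kra} gives the following.
\begin{enumerate}
\item[(K1)] $M(b,\lambda,1)$ is Schur if and only if there is no kiss from $b$ to $b$.
\item[(K2)] For $b\neq b'$, we have $\Hom_A(M(b,\lambda,1),M(b',\lambda',1))=0$ if and only if there is no kiss from $b$ to $b'$.
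\end{enumerate}

\begin{lemma}\label{lem-bands}
Schur systems correspond bijectively to non-empty finite multisets of bands with no kiss from any member to any member. The shape is given by the multiplicities, and the dimension by the total length.
\end{lemma}

\begin{proof}
Let $C_b$ be the closure of the union of the orbits of the $M(b,\lambda,1)$. It is irreducible, and it determines $b$. There are finitely many strings and bands of each length, so every Schur family equals $C_b$ for a band $b$ that does not kiss itself.

Conversely, for such a band $b$ the orbits have dimension $\dim\GL(\dd)-1$, so $\dim C_b=\dim\GL(\dd)$. An irreducible component containing $C_b$ is a Schur family. It therefore has the same dimension, and equals $C_b$. The lemma now follows from (K2).
\end{proof}

\subsection{The train tracks of a string algebra}
A band changes direction at its \emph{peaks}, where both adjacent arrows point away, and at its \emph{deeps}, where both point in. These \emph{turning points} cut it into directed paths, which we call its \emph{segments}.

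Let $\mathcal S$ be a non-empty set of paths of positive length outside $I$. We call $\mathcal S$ \emph{admissible} if:
\begin{enumerate}
\item[(A1)] no path, trivial or not, is both a proper initial part of a path in $\mathcal S$ and a proper terminal part of a path in $\mathcal S$;
\item[(A2)] the paths in $\mathcal S$ that start at a given vertex, if there are any, have exactly two different first arrows, and dually for the paths that end at a given vertex.
\end{enumerate}
There are finitely many admissible sets, since $A$ is finite-dimensional. By (A1), no vertex is both a starting point and an ending point of paths in $\mathcal S$.

We define a train track $\T_{\mathcal S}$ as follows. Its branches are the paths in $\mathcal S$, and its switches are their endpoints. The two sides of a switch correspond to the two arrows in (A2). Since $A$ is special biserial, the paths on one side have different lengths, and each prolongs the shorter ones. We order them by increasing length if they start at the switch, and by decreasing length if they end there.

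\begin{prop}\label{prop-model}
There is a shape-preserving bijection between the Schur systems of $A$ and the pairs $(\mathcal S,w)$, where $\mathcal S$ is admissible and $w\in V_+(\T_{\mathcal S})$ is integral. The system corresponding to $(\mathcal S,w)$ has dimension $\sum_{p\in\mathcal S}\operatorname{length}(p)\,w_p$.
\end{prop}

\begin{proof}
Given a multiset of bands, let $\mathcal S$ be the set of its segments and let $w_p$ be the number of occurrences of the segment $p$. Then (A2) holds, and $\sum\operatorname{length}(p)w_p$ is the total length.

Call a kiss \emph{short} if its string is trivial or directed, and \emph{long} otherwise. A short kiss is exactly a violation of (A1). So in the absence of short kisses, $\mathcal S$ is admissible and $w$ is a weight on $\T_{\mathcal S}$.

To describe long kisses, let $P$ be a turning point at a switch $x$, and let $\sigma$ be a side of $x$. Write $R_\sigma(P)$ for the infinite walk read from $P$ on the side $\sigma$. Where two such walks first differ, one follows an arrow and the other an inverse arrow, because $A$ is a string algebra. Declare the former to be the larger. This is a linear order, and on first segments it induces the order on $\sigma$ chosen above. A long kiss contains a turning point in its interior. Hence there is a long kiss if and only if two turning points $P,P'$ at some switch satisfy
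\begin{equation}\label{eq-kiss}
R_\sigma(P)>R_\sigma(P')\quad\text{for both sides }\sigma.
\end{equation}

Now let $(\mathcal S,w)$ be as in the statement. Each closed leaf of $X(w)$ spells a closed walk whose powers are strings. This walk is a band, because a leaf closes after one minimal period of its itinerary. Distinct cylinders give distinct bands, and we take the widths as multiplicities. The resulting multiset has segment data $(\mathcal S,w)$, and its shape is that of $w$.

The walk read from a non-integral point $t\in I_\sigma$ is weakly increasing in $t$. For points in different blocks, this holds by the order on $\sigma$. For points in the same block, crossing the rectangle and the next switch is a translation, and we repeat the argument there. The two sides of a switch are glued in opposite orders, so \eqref{eq-kiss} is impossible. Thus we have obtained a Schur system.

It remains to show that every multiset without kisses arises in this way from its own segment data. Orient each band and number its copies. For a side $\sigma$ of a switch $x$, order the $w_x$ turning points at $x$ by $R_\sigma$. By periodicity, a tie occurs only between corresponding points on copies of one band. Break it by increasing copy number if the band departs through $\sigma$, and by decreasing copy number otherwise. Since \eqref{eq-kiss} never holds, the orders for the two sides of $x$ are opposite.

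The turning points whose first segment on the side $\sigma$ is $p$ form a consecutive block. Suppose that $p$ leads from such a point $P$ to the turning point $P^*$, arriving on the side $\sigma'$, and let $\sigma''$ be the opposite side. Then $R_\sigma(P)$ is $p$ or $p^{-1}$ followed by $R_{\sigma''}(P^*)$. Moreover, the band departs from $P$ through $\sigma$ if and only if it departs from $P^*$ through $\sigma''$. Hence the map $P\mapsto P^*$ is increasing for the order of $\sigma''$, and so decreasing for the order of $\sigma'$.

Place the turning points, in order, at $\frac12,\frac32,\ldots,w_x-\frac12$ in each $I_\sigma$. We have shown that the given bands are then exactly the leaves of $X(w)$ through these points.
\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{main-thm}]
We may assume that $A$ is a string algebra. By Proposition \ref{prop-model}, $N_\mm(A,D)$ is the sum, over the finitely many admissible sets $\mathcal S$, of the number of integral $w\in V_+(\T_{\mathcal S})$ of shape $\mm$ with $\sum_p\operatorname{length}(p)w_p\leq D$. Theorem \ref{track-thm} applies to each summand. If all of them are eventually constant, so is the sum. Otherwise, we take for $r$ the largest exponent that occurs, and for $c$ the sum of the corresponding constants.
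\end{proof}

We finish by showing that all exponents occur, using the gentle algebras studied in \cite{DLP}.

\begin{ex}\label{ex-chain}
For $n\geq3$, let $A_n$ have vertices $1,\ldots,n$ and arrows $a_i,b_i\colon i\to i+1$, and let every path that contains both an $a$-arrow and a $b$-arrow be zero. We claim that
$$N_{(1)}(A_n,D)\sim c_nD^{n-1}\quad\text{with }c_n>0.$$

Let $\mathcal S$ be admissible, and regard its $a$-paths as the edges of a graph on $\{1,\ldots,n\}$. This graph is a forest, since a shortest edge of a cycle would violate (A1). The same holds for the $b$-paths. The weights of the at most $n-1$ $a$-paths determine all the $w_x$, and these determine the weights on the second forest. Hence $\dim V(\T_{\mathcal S})\leq n-1$, and $N_{(1)}(A_n,D)=O(D^{n-1})$.

Now let $\mathcal S$ consist of all non-zero paths of positive length that start at $1$. A weight is given by one number $\lambda_j$ for the two paths from $1$ to $j$, so $\dim V(\T_{\mathcal S})=n-1$. The foliation is orientable. Its return map to the interval at the switch $1$ is the interval exchange that reverses the order of the $n-1$ blocks.

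Take $\lambda=(2,\ldots,2,1)$. On the $2n-3$ half-integral points, the return map is the product of the involutions $(1\,2)(3\,4)\cdots(2n-5,\,2n-4)$ and $i\mapsto 2n-2-i$. Together these involutions link the points into a single path, so their product is a single cycle. Thus $\lambda$ has shape $(1)$.

The cusps on the two sides have opposite parity, so there is no connection of length $0$. The set $W$ from the proof of Lemma \ref{lem-transitive} meets the interval, up to the cusps, in a non-empty upper interval that is invariant under the exchange. Only the whole interval has this property. So $W$ is dense in its component of $\widehat X$, and it equals that component because it meets each middle segment in an upper interval. Thus $\lambda$ is transitive.

By Proposition \ref{prop-density}, the shape $(1)$ has positive density near $\lambda$. The claim now follows from Theorem \ref{main-thm}.

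For $n=3$, there are two tracks with a two-dimensional space of weights. On each, the Schur families correspond to the coprime pairs $(s,t)$ of positive integers and have dimension $2s+4t$. Therefore
$$N_{(1)}(A_3,D)\sim\frac{3}{4\pi^2}\,D^2.$$
\end{ex}

\end{document}
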